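\documentclass[reqno,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\bus}{{\rm b}}
\newcommand{\sfd}{{\sf d}}
\newcommand{\dd}{{\rm d}}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\Id}{{\rm Id}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\Lap}{{\sf L}}
\newcommand{\Fl}{{\sf Fl}}
\newcommand{\eps}{\varepsilon}

\title{From Ricci bounds to torus factors in the Finsler setting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Cheeger--Gromoll structure theorem for closed Finsler manifolds: if the Ricci curvature, weighted or not, is non-negative, then a finite cover is diffeomorphic to the product of a torus and a simply connected manifold. No Berwald, reversibility or $S$-curvature assumption is made. The method also gives the splitting, maximal diameter and maximal volume entropy theorems for the unweighted Ricci curvature.
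\end{abstract}

\tableofcontents

\section{Introduction}

By the splitting theorem of Cheeger and Gromoll \cite{CG1}, a complete Riemannian manifold with non-negative Ricci curvature which contains a line is a product. The second factor satisfies the same curvature bound, so the theorem can be applied again. This leads to the structure theorem for closed manifolds \cite{CG1,CG2}: up to a finite cover, they are diffeomorphic to a torus times a simply connected manifold. The corresponding rigidity results for positive and negative lower bounds are Cheng's maximal diameter theorem \cite{Cheng} and the volume entropy theorem of Ledrappier and Wang \cite{LW}.

A common scheme for results of this kind emerged from the work on $\sf RCD$ spaces, with Gigli's splitting theorem \cite{Gigli} and the `volume cone implies metric cone' theorem of De Philippis and Gigli \cite{DPG}; see also \cite{Connell}. Equality in a comparison theorem determines the Laplacian of a Busemann-type function $\bus$. Equality in the Bochner inequality then determines its Hessian, and the gradient flow of $\bus$ turns out to rescale the Dirichlet energy. The geometry is recovered from this flow. The energy is required to be quadratic, an assumption designed to exclude Finsler metrics.

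Much less is known for Finsler manifolds. The Ricci curvature $\Ric$, the trace of the flag curvature, is defined without reference to a measure. Shen \cite{ShenVol} obtained volume comparison and growth estimates for fundamental groups. Ohta \cite{OhtaInt} introduced weighted curvatures $\Ric_N$ depending on a measure, and proved in \cite{OhtaSpl} that under $\Ric_N\ge0$ a line yields a diffeomorphic and measure preserving splitting $\R\times\Sigma$. No curvature bound is known on $\Sigma$, and the iteration of the splitting, with its topological consequences, is carried out in \cite{OhtaSpl} only for Berwald metrics. To our knowledge two problems have remained open. One is the structure theorem for closed Finsler manifolds. The other is the splitting theorem under the plain assumption $\Ric\ge0$. The latter is not an instance of the weighted theory, because a measure with vanishing $S$-curvature need not exist \cite{OhtaS}.

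\bigskip

We solve both problems. To treat the two notions of curvature at once we follow \cite{LMO} and call \emph{weight} any smooth, positively $0$-homogeneous function $\psi$ on $TM\setminus0$. We put
\[
\Ric_\psi:=\Ric+\psi'',
\]
where primes denote derivatives along the geodesic flow. The choice $\psi=0$ gives $\Ric$. If $\psi$ is the distortion of a measure we get Ohta's $\Ric_\infty$, which is at least $\Ric_N$ for every $N\ge\dim M$.

\begin{theorem}\label{thm:main}
Let $(M,F)$ be a closed Finsler manifold of dimension $n\ge2$ with $\Ric_\psi\ge0$ for some weight $\psi$. Then:
\begin{itemize}
\item[1)] $M$ is a smooth fibre bundle over the torus of dimension $b_1(M)$.
\item[2)] A finite cover of $M$ is diffeomorphic to $\T^m\times Z$ for some $m\ge 0$, with $Z$ closed and simply connected. In particular $\pi_1(M)$ is virtually abelian and the universal cover is diffeomorphic to $\R^m\times Z$.
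\item[3)] If $M$ is aspherical, and in particular if $b_1(M)=n$, then $F$ is locally Minkowski.
\end{itemize}
\end{theorem}

The splitting theorem, which is the first step of the proof, reads as follows. Here $g_v$ is the fundamental tensor and $R_v$ the Riemann curvature operator of $F$ at the vector $v$.

\begin{theorem}\label{thm:line}
Let $(M,F)$ be complete, with $\Ric_\psi\ge0$ for some bounded weight $\psi$, and let $\gamma:\R\to M$ be a line. Then there is exactly one $1$-Lipschitz function $\bus$ with $\bus(\gamma_t)=t$ for all $t$. It is smooth, $V:=\nabla\bus$ is a unit vector field parallel for the Riemannian metric $g_V$, and $R_V=0$. The flow of $V$ identifies $(M,g_V)$ with the Riemannian product $\R\times\{\bus=0\}$.
\end{theorem}

We add a few comments. When $\psi$ comes from a measure, the splitting in Theorem \ref{thm:line} is due to Ohta. Theorem \ref{thm:main} is new in that case as well, except that for reversible $F$ and $\Ric_N\ge0$ with $N<\infty$, virtual abelianness can be deduced by blow-down from the recent preprint \cite{Carnot}. The flow of $V$ need not preserve $F$, see Remark \ref{rmk:example}, so the product structure cannot be made isometric. We do not claim that the splitting can be iterated on an arbitrary non-compact manifold.

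In the last section we deal with non-zero bounds on the unweighted curvature. If $\Ric\ge n-1$ and the diameter is $\pi$, then $M$ is homeomorphic to a sphere. If $M$ is closed, $\Ric\ge-(n-1)$ and the volume entropy is $n-1$, then $F$ is a \emph{Riemannian} hyperbolic metric.

The proof follows the scheme of \cite{DPG}, with two changes. The first concerns the energy. Although the Finsler energy is neither quadratic nor invariant under the flow, its second variation at $\bus$ is a Dirichlet form of the metric $g_{\nabla\bus}$, and it is on this metric that the flow acts rigidly. To reach this conclusion without a preferred measure, we add to the Finsler Laplacian a first order term which absorbs the $S$-curvature and does not affect the strong comparison principle.

The second change is that we never iterate. Different lines preserve different Riemannian metrics, so it is not clear how to combine their flows. We show instead that every cohomology class of a closed manifold yields a parallel field, and we select a \emph{single} class whose field winds around $M$ in a totally irrational direction. The closure of its flow is a torus of isometries which is large enough to produce the whole factor $\T^m$.

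\section{Preliminaries}\label{se:prel}

We refer to \cite{BCS,Shen} for Finsler geometry. Manifolds are connected, without boundary and of dimension $n\ge2$. The metric $F$ is positively $1$-homogeneous, smooth on $TM\setminus0$, and $g_v:=\frac12\partial_v^2F^2$ is positive definite. It need not be reversible, so the distance $\sfd$ need not be symmetric. Complete means forward and backward complete. Geodesics have unit speed, curvature bounds refer to unit vectors, and a line is a geodesic with $\sfd(\gamma_s,\gamma_t)=t-s$ for all $s<t$. We write $\gamma^v$ for the geodesic with initial velocity $v$, and $F^*$ for the dual norm.

The gradient of $u$ is $\nabla u:=\ell(x,\dd u)$, where $\ell:=\frac12\partial_p(F^*)^2$ is the Legendre map. The matrix $g^{ij}(x,p):=\partial_{p_j}\ell^i$ is smooth and $0$-homogeneous for $p\ne0$. It is thus bounded and uniformly positive definite, locally in $x$.

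Let $u$ be smooth with $F^*(\dd u)=1$ on an open set, and put $V:=\nabla u$ and $g:=g_V$. Then $V$ is also the $g$-gradient of $u$, and its integral curves are geodesics for both $F$ and $g$. The operator $R_V$ coincides with the Jacobi operator of $g$ in the direction $V$, see \cite[Section 6.2]{Shen}. Hence the $g$-Hessian $H$ of $u$, seen as an endomorphism, satisfies $HV=0$ and the Riemannian Riccati and Bochner identities
\begin{equation}\label{eq:bochner}
\nabla^g_VH+H^2+R_V=0,\qquad\qquad V(\Delta_gu)+|H|^2+\Ric(V)=0.
\end{equation}

Fix a weight $\psi$ and an auxiliary smooth positive measure $\mu$. On a covering space we always use the lifts of $F,\psi,\mu$. The distortion $\tau$ is the weight defined by $\vol_{g_v}=e^{\tau(v)}\mu$. We shall work with the operator
\begin{equation}\label{eq:L}
\Lap u:={\rm div}_\mu(\nabla u)+(\tau-\psi)'(\nabla u).
\end{equation}
The function $\sigma(x,p):=(\tau-\psi)'(\ell(x,p))$ is $1$-homogeneous in $p$ and smooth for $p\neq0$. Extended by $0$ at $p=0$, it is locally Lipschitz. For locally Lipschitz $u$ we read \eqref{eq:L} in the sense of distributions:
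\[
\langle\Lap u,\varphi\rangle:=\int-\dd\varphi(\nabla u)+\varphi\,\sigma(x,\dd u)\,\dd\mu .
\]
If $u$ is smooth and $\dd u\ne0$, then in a chart
\begin{equation}\label{eq:chart}
\Lap u=g^{ij}(x,\dd u)\,\partial_{ij}u+B(x,\dd u),
\end{equation}
with $B$ smooth and $1$-homogeneous in $p\ne0$. If moreover $F^*(\dd u)=1$, then $\Delta_gu={\rm div}_\mu V+V(\tau(V))$. The integral curves of $V$ being geodesics, this gives
\begin{equation}\label{eq:Leik}
\Lap u=\Delta_gu-\psi'(V).
\end{equation}
The reverse metric $F(-v)$ with the weight $\psi(-v)$ satisfies the same curvature bounds, and its operator $\overleftarrow\Lap$ obeys
\begin{equation}\label{eq:rev}
\overleftarrow\Lap(-u)=-\Lap u.
\end{equation}

From now on $F$ is complete. Let $z\in M$ and $r:=\sfd(z,\cdot)$, let $\dd v$ be a smooth positive measure on the unit sphere $S_z$ at $z$, and let ${\rm cut}(v)$ be the cut distance. The map $(t,v)\mapsto\gamma^v_t$ is a diffeomorphism from $\{0<t<{\rm cut}(v)\}$ onto an open set of full measure, on which $r$ is smooth. Let $J(t,v)$ be the density of $e^{-\psi(\nabla r)}\vol_{g_{\nabla r}}$ in these coordinates. Then $J/t^{n-1}$ is smooth and positive up to $t=0$, and
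\begin{equation}\label{eq:polar}
\mu=e^{\psi-\tau}J\,\dd t\,\dd v,\qquad\qquad\partial_t\log J=\Lap r.
\end{equation}
If $z$ is an interior point of a minimizing geodesic, then none of the later points of that geodesic, the final one included, is a cut point of $z$.

A function $u$ is $\lambda$-Lipschitz if $u(y)-u(x)\le\lambda\sfd(x,y)$ for all $x,y$. A geodesic is \emph{calibrated} by a $1$-Lipschitz function $u$ if $u(\gamma_t)-t$ is constant, and in this case it is minimizing. We call $u$ \emph{distance-like} on an open set $\Omega$ if every $x\in\Omega$ is the final point of a calibrated geodesic, whose length is bounded below locally uniformly in $x$. For any other point $z$ of this geodesic,
\begin{equation}\label{eq:support}
u\le u(z)+\sfd(z,\cdot),\qquad\text{with equality at }x.
\end{equation}
Choosing $z$ at a small fixed distance from $x$, we get smooth upper supports with locally uniform $C^2$ bounds. Therefore $u$ is locally semiconcave in charts, with constants depending only on $F$ and on the bound for the length, and $F^*(\dd u)=1$ a.e. A smooth solution of $F^*(\dd u)=1$ on all of $M$ is distance-like, since it calibrates the integral curves of $\nabla u$.

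We recall two properties of semiconcave functions, see \cite{CS}. They have a second order Taylor expansion at a.e.\ point, so that \eqref{eq:chart} has a pointwise meaning a.e. Also, if $u_j\to u$ locally uniformly with uniform semiconcavity constants and $x_j\to x$, then
\begin{equation}\label{eq:stab}
\dd u_j(x_j)\to\dd u(x)\qquad\text{whenever these differentials exist.}
\end{equation}
In this situation $\Lap u_j\to\Lap u$ as distributions, by dominated convergence.

\begin{lemma}\label{le:reg}
Let $u$ be locally semiconcave on an open set, with $F^*(\dd u)=1$ a.e.
\begin{itemize}
\item[i)] If $f$ is continuous and $\Lap u\le f$ pointwise a.e., then $\Lap u\le f$ as distributions.
\item[ii)] If $f$ is smooth and $\Lap u=f(u)$ as distributions, then $u$ is smooth.
\end{itemize}
\end{lemma}
\begin{proof}
Work in a chart where $D^2u\le C\,\Id$ and let $u_\eps$ be the mollifications of $u$. The vector field $\nabla u_\eps$ is Lipschitz. There are $C',\lambda>0$ independent of $\eps$ such that
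\begin{equation}\label{eq:moll}
\Lap u_\eps\le C'-\lambda\,\tr(C\,\Id-D^2u_\eps)\le C'\qquad\text{a.e.}
\end{equation}
Indeed, this follows from \eqref{eq:chart} where $\dd u_\eps\ne0$, while both $\Lap u_\eps$ and $D^2u_\eps$ vanish a.e.\ on $\{\dd u_\eps=0\}$. As $\eps\downarrow0$, the functions $\Lap u_\eps$ converge to the distribution $\Lap u$ weakly, and to the pointwise value of $\Lap u$ a.e. Fatou's lemma applied to $C'-\Lap u_\eps$ gives (i).

In case (ii), passing to the limit in \eqref{eq:moll} shows that the non-negative matrix valued measure $C\,\Id-D^2u$ has a bounded density. Thus $u\in C^{1,1}$, and $\dd u$ never vanishes. By \eqref{eq:chart}, $u$ solves a linear elliptic equation with Lipschitz coefficients and right hand side. Hence $u\in C^{2,\alpha}$ by \cite[Theorem 9.19]{GT}, and the Schauder theory gives smoothness.
\end{proof}

The next lemma is a standard linearization; compare \cite{AGH,OhtaSpl}.

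\begin{lemma}[Strong comparison]\label{le:strong}
Let $u\ge w$ be locally Lipschitz on a connected open set, with $F^*(\dd u)=F^*(\dd w)=1$ a.e.\ and $\Lap u\le\Lap w$. If $u=w$ at some point, then $u\equiv w$.
\end{lemma}
\begin{proof}
Put $p_t:=(1-t)\dd w+t\,\dd u$. At a.e.\ point, $p_t$ vanishes for at most one $t$. We can therefore define, in a chart,
\[
A^{ij}:=\int_0^1g^{ij}(x,p_t)\,\dd t,\qquad\beta^i:=\int_0^1\partial_{p_i}\sigma(x,p_t)\,\dd t .
\]
These coefficients are locally bounded and $A$ is locally uniformly elliptic. The function $e:=u-w\ge0$ satisfies ${\rm div}_\mu(A\,\dd e)+\beta\cdot\dd e\le0$ weakly. Its zero set is open by \cite[Theorem 8.19]{GT}.
\end{proof}

Finally, we shall use Akbar-Zadeh's theorem \cite{AZ}, see also \cite[Section 12.4]{BCS}: a closed Finsler manifold of constant flag curvature $\kappa$ is locally Minkowski if $\kappa=0$, and Riemannian if $\kappa<0$.

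\section{Main}

The following is in force for the whole section.

\begin{assumption}\label{ass}
$(M,F)$ is complete, $|\psi|\le a$ for some $a\geq0$, and $\Ric_\psi\ge0$.
\end{assumption}

\subsection{The Busemann function $\bus$: Laplacian and regularity}

We begin with the Laplacian comparison. The computation is the one of Wei and Wylie \cite{WW}.

\begin{proposition}\label{prop:comp}
Let $r=\sfd(z,\cdot)$. Away from $z$ and its cut locus,
\begin{equation}\label{eq:comp}
\Lap r\le\frac{n-1+4a}{r}.
\end{equation}
If $u$ is $1$-Lipschitz and every point is the final point of a calibrated geodesic defined on $(-\infty,0]$, then $\Lap u\le0$.
\end{proposition}
\begin{proof}
Along a geodesic from $z$, let $y(t)$ be the value of $\Delta_{g}r$, with $g=g_{\nabla r}$, and let $\psi(t)$ be the value of $\psi(\nabla r)$. By \eqref{eq:bochner} and $|H|^2\ge y^2/(n-1)$,
\[
(t^2y)'\le2ty-\frac{t^2y^2}{n-1}+t^2\psi''\le n-1+t^2\psi''.
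\]
Since $t^2y\to0$ as $t\downarrow0$, two integrations by parts give
\[
T^2y(T)\le(n-1)T+T^2\psi'(T)-2T\psi(T)+2\int_0^T\psi\,\dd t .
\]
By \eqref{eq:Leik}, this implies \eqref{eq:comp}.

Now let $u$ be as in the statement, so that it is distance-like. Let $x$ be a point where $u$ has a second order expansion. Let $z$ be the point at distance $T$ before $x$ on a calibrated geodesic. Then $r=\sfd(z,\cdot)$ is smooth near $x$, and \eqref{eq:support} gives $\dd u=\dd r$ and $D^2u\le D^2r$ at $x$. Thus $\Lap u(x)\le(n-1+4a)/T$ by \eqref{eq:chart} and \eqref{eq:comp}. We let $T\to\infty$ and apply Lemma \ref{le:reg}(i).
\end{proof}

Given a line $\gamma$, define
\[
\bus^+(x):=\lim_{t\to\infty}\big(\sfd(\gamma_{-t},x)-t\big),\qquad\bus^-(x):=\lim_{t\to\infty}\big(t-\sfd(x,\gamma_t)\big).
\]
By the triangle inequality the limits are monotone and finite, $\bus^\pm$ are $1$-Lipschitz, $\bus^+\ge\bus^-$, and $\bus^\pm(\gamma_t)=t$.

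\begin{proposition}\label{prop:bus}
We have $\bus^+=\bus^-=:\bus$. This function is smooth, with $F^*(\dd\bus)=1$ and $\Lap\bus=0$. It is the only $1$-Lipschitz function with $\bus(\gamma_t)=t$ for all $t$.
\end{proposition}
\begin{proof}
For each $x$, minimizing geodesics from $\gamma_{-t}$ to $x$ subconverge as $t\to\infty$. The limit is defined on $(-\infty,0]$, ends at $x$ and is calibrated by $\bus^+$. Hence $\Lap\bus^+\le0$ by Proposition \ref{prop:comp}. The function $-\bus^-$ plays the role of $\bus^+$ for the reverse metric and the reversed line, so \eqref{eq:rev} gives $\Lap\bus^-\ge0$. Lemma \ref{le:strong} yields $\bus^+=\bus^-$. Therefore $\Lap\bus=0$, and $\bus$ is smooth by Lemma \ref{le:reg}(ii).

Finally, any $1$-Lipschitz $u$ with $u(\gamma_t)=t$ satisfies $t-\sfd(x,\gamma_t)\le u(x)\le\sfd(\gamma_{-t},x)-t$. Thus $\bus^-\le u\le\bus^+$.
\end{proof}

\subsection{Gradient flow of $\bus$: effect on the osculating metric}

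Put $V:=\nabla\bus$ and $g:=g_V$. The integral curves of $V$ are geodesics, so its flow $\Fl_t$ is defined for all times.

\begin{proposition}\label{prop:flow}
$V$ is $g$-parallel and $R_V=0$. The maps $\Fl_t$ preserve $g$ and the measure $e^{-\psi(V)}\vol_g$, and hence the Dirichlet energy $\frac12\int|\dd f|_g^2\,e^{-\psi(V)}\dd\vol_g$.
\end{proposition}
\begin{proof}
By \eqref{eq:Leik}, the equation $\Lap\bus=0$ reads $\Delta_g\bus=\psi'(V)$. It says that $V$ is divergence free for the stated measure. It also gives $V(\Delta_g\bus)=\psi''(V)$, so the second identity in \eqref{eq:bochner} becomes
\[
|H|^2+\Ric_\psi(V)=0.
\]
Both terms are non-negative, hence $H=0$. The first identity in \eqref{eq:bochner} then gives $R_V=0$.
\end{proof}

Since $\bus\circ\Fl_t=\bus+t$, the map $(t,x)\mapsto\Fl_t(x)$ is a diffeomorphism from $\R\times\{\bus=0\}$ to $M$. By Proposition \ref{prop:flow} it pulls $g$ back to a product metric. This proves Theorem \ref{thm:line}.

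\subsection{From cohomology classes to lines}

For the rest of the section $M$ is closed. Every weight on $M$ is bounded, so Assumption \ref{ass} holds on all covers of $M$. Let $\tilde M$ be the universal cover and $\Gamma$ its deck group. We identify $H^1(M;\R)$ with ${\rm Hom}(\Gamma,\R)$, and say that $u:\tilde M\to\R$ \emph{represents} $c$ if
\[
u(\alpha x)=u(x)+c(\alpha)\qquad\forall\alpha\in\Gamma,\ x\in\tilde M.
\]
Let $\|c\|$ be the least $\lambda\ge0$ such that $c$ has a $\lambda$-Lipschitz representative. Primitives of closed forms show that $\|c\|<\infty$, and the minimum is attained by the Arzel\`a--Ascoli theorem. The function $\|\cdot\|$ is convex, positively homogeneous, and positive for $c\ne0$. In particular $\mathcal S:=\{\|c\|=1\}$ is a topological sphere of dimension $b_1(M)-1$.

The existence of a calibrated line in the next proof is a basic fact of Aubry--Mather theory \cite{Mather}. We include the short argument.

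\begin{proposition}\label{prop:class}
Each $c\in\mathcal S$ has a $1$-Lipschitz representative $\bus_c$, unique up to constants. It is smooth, and $\nabla\bus_c$ descends to a unit vector field $V_c$ on $M$ which is parallel for $g_c:=g_{V_c}$ and satisfies $R_{V_c}=0$. For every $x\in M$, the map $c\mapsto V_c(x)$ is continuous and injective on $\mathcal S$.
\end{proposition}
\begin{proof}
Let $u$ be a $1$-Lipschitz representative. We claim that for each $T>0$ it calibrates a geodesic of length $T$. Suppose not. The set of pairs with $\sfd(x,y)=T$ is compact modulo $\Gamma$, so there is $\lambda\in(0,1)$ with $u(y)-u(x)\le\lambda T$ for all of them. Cutting a minimizing geodesic into pieces of length $T$, we get
\[
u(y)-u(x)\le\lambda\sfd(x,y)+T\qquad\forall x,y\in\tilde M.
\]
Then $y\mapsto\inf_x\big(u(x)+\lambda\sfd(x,y)\big)$ is finite, $\lambda$-Lipschitz and represents $c$. This contradicts $\|c\|=1$ and proves the claim.

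We move the midpoints of these geodesics into a compact set by deck transformations and let $T\to\infty$. In the limit we obtain a line calibrated by $u$. By Theorem \ref{thm:line}, $u$ differs by a constant from the function $\bus$ of that line. This gives smoothness and the properties of $V_c$, which descends to $M$ because $\dd u$ is $\Gamma$-invariant.

If $u_0,u_1$ are two $1$-Lipschitz representatives, so is $\frac12(u_0+u_1)$. A line calibrated by the average is calibrated by both. Hence $u_0-u_1$ is constant, by the uniqueness in Theorem \ref{thm:line}.

Normalize the $\bus_c$ to vanish at a fixed point, and let $c_j\to c$ in $\mathcal S$. Every limit point of $\bus_{c_j}$ is a $1$-Lipschitz representative of $c$, so $\bus_{c_j}\to\bus_c$ locally uniformly. These functions are uniformly semiconcave, and \eqref{eq:stab} gives $V_{c_j}(x)\to V_c(x)$.

If $V_c(x)=V_{c'}(x)$, a lift of the geodesic with this initial velocity is a line calibrated by both $\bus_c$ and $\bus_{c'}$. Then $\bus_c-\bus_{c'}$ is constant, and so $c=c'$.
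\end{proof}

\subsection{The torus generated by the flow}

Suppose that $k:=b_1(M)\ge1$. For $c\in\mathcal S$ define the \emph{rotation vector} $\rho(c)\in H^1(M;\R)^*$ by
\begin{equation}\label{eq:rho}
\langle[\omega],\rho(c)\rangle:=\frac1{\vol_{g_c}(M)}\int_M\omega(V_c)\,\dd\vol_{g_c},\qquad\omega\text{ a closed $1$-form}.
\end{equation}
The right hand side depends only on $[\omega]$, because $V_c$ is divergence free for $g_c$.

\begin{lemma}\label{le:irr}
There is $c\in\mathcal S$ such that $\langle e,\rho(c)\rangle\ne0$ for every non-zero $e\in H^1(M;\Z)$.
\end{lemma}
\begin{proof}
The map $\rho$ is continuous, by Proposition \ref{prop:class} and dominated convergence. Taking $\omega=\dd\bus_c$ in \eqref{eq:rho} we get $\langle c,\rho(c)\rangle=1$. This settles the case $k=1$.

For $k\ge2$, identify $H^1(M;\R)$ and its dual with Euclidean $\R^k$. The maps $c\mapsto\rho(c)/|\rho(c)|$ and $c\mapsto c/|c|$ from $\mathcal S$ to $S^{k-1}$ are nowhere antipodal, and thus homotopic. The second is a homeomorphism, so the first is onto. It therefore takes a value outside the countably many hyperplanes $e^\perp$.
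\end{proof}

The passage from a parallel field to a torus action is classical, see \cite{Welsh}, and so is the splitting of homologically injective actions \cite{CR}. Lemma \ref{le:irr} is what makes the torus large enough.

\begin{proposition}\label{prop:torus}
$M$ is a smooth fibre bundle over $\T^k$ with connected fibre $Y$, and it is finitely covered by $\T^k\times Y$.
\end{proposition}
\begin{proof}
Take $c$ as in Lemma \ref{le:irr}. Let $G$ be the closure of the flow of $V_c$ in the compact Lie group of isometries of $(M,g_c)$. It is connected and abelian, hence a torus. Let $\omega_1,\dots,\omega_k$ be the $g_c$-harmonic forms representing a basis of $H^1(M;\Z)$, and let
\[
A:M\to\R^k/\Z^k,\qquad A(x):=\Big(\int_{x_0}^x\omega_1,\dots,\int_{x_0}^x\omega_k\Big).
\]
For $X$ in the Lie algebra of $G$, the Lie derivative $\mathcal L_X\omega_i=\dd(\omega_i(X))$ is both harmonic and exact. So $\omega_i(X)$ is constant, and
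\[
A(\exp(X)x)=A(x)+\big(\omega_1(X),\dots,\omega_k(X)\big).
\]
This defines a homomorphism $\theta:G\to\T^k$ with $A(hx)=A(x)+\theta(h)$ for $h\in G$.

The constants $\omega_i(V_c)=\langle[\omega_i],\rho(c)\rangle$ are linearly independent over $\mathbb Q$, by the choice of $c$. By Kronecker's theorem the image of the flow of $V_c$ under $\theta$ is dense, so $\theta$ is onto. Consequently $A$ is a submersion, and a fibre bundle since $M$ is closed. Its fibre $Y:=A^{-1}(0)$ is connected, because $A$ is surjective on fundamental groups.

Let $G'\subset G$ be a $k$-dimensional subtorus whose Lie algebra is a rational complement of $\ker\dd\theta$. The orbits of $G'$ are transverse to $Y$ and of complementary dimension. So $(h,y)\mapsto hy$ is a local diffeomorphism from $G'\times Y$ to $M$. Both manifolds being closed and connected, it is a finite covering.
\end{proof}

\subsection{Back to the topology and conclusion}

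\begin{proof}[Proof of Theorem \ref{thm:main}]
Point (1) is contained in Proposition \ref{prop:torus}, and is trivial if $b_1(M)=0$. It applies to every finite cover of $M$, so all these covers have first Betti number at most $n$.

For point (2), we first check that $\Gamma$ has polynomial growth. Use the polar coordinates \eqref{eq:polar} on $\tilde M$, and fix $\delta>0$ smaller than the injectivity radius at the centre. By \eqref{eq:comp} we have $J(t,v)\le Ct^{n-1+4a}$ for $\delta\le t<{\rm cut}(v)$. Since $\psi-\tau$ is bounded, balls of radius $R\geq 1$ have $\mu$-measure at most $C'R^{n+4a}$. As $F$ is comparable to a Riemannian metric on $M$, Milnor's argument \cite{Milnor} shows that $\Gamma$ has polynomial growth. By Gromov's theorem \cite{Gromov}, $\Gamma$ is virtually nilpotent.

Now choose a finite cover $M_1$ of $M$ with the largest first Betti number, say $m$. By Proposition \ref{prop:torus}, $M_1$ is finitely covered by $\T^m\times Y$ with $Y$ closed and connected; if $m=0$ we take $Y=M_1$. For any finite cover $Y'$ of $Y$, the manifold $\T^m\times Y'$ is a finite cover of $M$. Maximality of $m$ gives $b_1(Y')=0$. The group $\pi_1(Y)$ is finitely generated and virtually nilpotent, and an infinite finitely generated nilpotent group has infinite abelianization. Hence $\pi_1(Y)$ is finite, and we let $Z$ be the universal cover of $Y$.

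For point (3), note that if $b_1(M)=n$ then $M$ covers $\T^n$ by point (1), and so is aspherical. If $M$ is aspherical, the closed manifold $Z$ is contractible and hence a point. Passing to a finite cover we may thus assume $M=\T^n$. For each $x$, the map $c\mapsto V_c(x)$ is a continuous injection between the $(n-1)$-spheres $\mathcal S$ and $S_x$. By invariance of domain it is onto. Therefore $R_v=0$ for every unit vector $v$, and Akbar-Zadeh's theorem applies.
\end{proof}

\begin{remark}\label{rmk:example}
The flow need not preserve $F$. Let $F_0$ be the product metric on $S^1\times S^{n-1}$, $n\ge3$, and let $\partial_\theta$ be the unit field along $S^1$. Let $\chi$ be a weight which vanishes near $\pm\partial_\theta$ and is not invariant under the rotations of $S^1$. The Ricci curvature of $F_0$ is uniformly positive on the unit vectors in the support of $\chi$. So for small $\eps>0$ the metric $F:=(1+\eps\chi)F_0$ has $\Ric\ge0$, with equality only in the directions $\pm\partial_\theta$. It follows that $V_c=\pm\partial_\theta$, whose flow does not preserve $F$.
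\end{remark}

\section{Variants}

In this section $\psi=0$. The following lemma replaces Proposition \ref{prop:flow}. It is the counterpart of the identity ${\rm Hess}(\bus)=\Id$ in \cite{DPG}.

\begin{lemma}\label{le:cone}
Let $\Ric\ge(n-1)\kappa$, and let $s>0$ solve $s''=-\kappa s$ on an interval. Let $u$ be a smooth function from an open set to that interval, with
\[
F^*(\dd u)=1,\qquad\Lap u=(n-1)\frac{s'}s(u).
\]
Then $H=\frac{s'}s(u)\,\Id$ and $R_V=\kappa\,\Id$ on the $g$-orthogonal complement of $V$. In particular, the flow of $V$ maps level sets of $u$ to level sets, multiplying their $g$-lengths by $s(u+t)/s(u)$.
\end{lemma}
\begin{proof}
Put $q:=s'/s$, so that $q'+q^2+\kappa=0$. By \eqref{eq:bochner} and \eqref{eq:Leik},
\[
0=(n-1)q'(u)+|H|^2+\Ric(V)\ge(n-1)\big(q'+q^2+\kappa\big)(u)=0.
\]
Equality in $|H|^2\ge(\tr H)^2/(n-1)$ gives the formula for $H$. The first identity in \eqref{eq:bochner} gives the one for $R_V$.
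\end{proof}

We first consider the maximal diameter theorem. Versions for vanishing $S$-curvature and for the measure contraction property are in \cite{KY} and \cite{OhtaSusp}.

\begin{theorem}\label{thm:diam}
Let $(M,F)$ be complete with $\Ric\ge n-1$, and suppose that $\sfd(p,q)=\pi$ for some $p,q\in M$. Then every geodesic from $p$ reaches $q$ at time $\pi$, and $M$ is homeomorphic to $S^n$. The function $u:=\sfd(p,\cdot)$ is smooth on $M\setminus\{p,q\}$, where $g_{\nabla u}$ is a warped product $\dd u^2+\sin^2(u)\,g_0$.
\end{theorem}
\begin{proof}
By the Bonnet--Myers theorem, $M$ is compact with diameter $\pi$. Put $w:=\pi-\sfd(\cdot,q)$, so that $u\ge w$. The contact set $\{u=w\}$ is non-empty and closed in the connected set $\Omega:=M\setminus\{p,q\}$. Near any of its points, both $u$ and $w$ take values in $(0,\pi)$.

By \eqref{eq:bochner}, distance functions satisfy $\Lap r\le(n-1)\cot r$ before the cut locus. We argue as in Proposition \ref{prop:comp}, letting $T\uparrow u(x)$, and do the same for the reverse metric. Near the contact set this gives
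\[
\Lap u\le(n-1)\cot u\le(n-1)\cot w\le\Lap w .
\]
By Lemma \ref{le:strong} the contact set is open. Hence $u=w$ and $\Lap u=(n-1)\cot u$ on $\Omega$. Lemma \ref{le:reg} gives smoothness, and Lemma \ref{le:cone} with $s=\sin$ gives the warped product structure.

A geodesic from $p$ is calibrated by $u$ for a short time. It is therefore an integral curve of $\nabla u$ up to time $\pi$, when it reaches $q$ because $u=w$. So $\exp_p$ maps $\{F<\pi\}$ homeomorphically onto $M\setminus\{q\}$, and $M$ is the one-point compactification of $\R^n$.
\end{proof}

For closed $M$, the \emph{volume entropy} is $h(F):=\limsup_{R\to\infty}\frac1R\log\mu(B_R)$, where $B_R$ is the forward ball of radius $R$ about a fixed point $z\in\tilde M$. It does not depend on $\mu$ or $z$.

\begin{theorem}\label{thm:entropy}
Let $(M,F)$ be closed with $\Ric\ge-(n-1)$. Then $h(F)\le n-1$, and equality holds if and only if $F$ is a Riemannian metric of constant curvature $-1$.
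\end{theorem}
\begin{proof}
Hyperbolic metrics have entropy $n-1$. We prove the inequality and the converse. The first step adapts Liu's proof \cite{Liu} of the Riemannian theorem. The last is a direct form of the fact that a volume preserving flow has no proper hyperbolic attractor.

\medskip
\noindent{\bf Step 1: from volume growth to a solution of $\Lap u=n-1$.}
Let $r:=\sfd(z,\cdot)$ on $\tilde M$. By \eqref{eq:bochner} we have $\Lap r\le(n-1)\coth r$ before the cut locus. By \eqref{eq:polar}, the function
\[
f(t,v):=\frac{J(t,v)}{\sinh^{n-1}t}\quad\text{for }t<{\rm cut}(v),\qquad f(t,v):=0\quad\text{otherwise},
\]
is bounded and non-increasing in $t$. Put $\Theta(t):=\int_{S_z}f(t,v)\,\dd v$. Since $\tau$ is bounded, $\mu(\{t_0<r<t_1\})$ is comparable to $\int_{t_0}^{t_1}\Theta(t)\sinh^{n-1}t\,\dd t$. In particular $h(F)\le n-1$.

Consider the distribution $\nu:=(n-1)\coth(r)\,\mu-\Lap r$ on $\tilde M\setminus\{z\}$. For a test function $\varphi$, writing $\varphi$ and $\tau$ for their values along $\gamma^v$, we have
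\[
\begin{split}
\langle\nu,\varphi\rangle&=\int_{S_z}\int_0^\infty\partial_t\big(\varphi e^{-\tau}\sinh^{n-1}t\big)f\,\dd t\,\dd v\\
&=\int_{S_z}\int_0^\infty\varphi e^{-\tau}\sinh^{n-1}t\;(-\partial_tf)(\dd t)\,\dd v .
\end{split}
\]
The measure $-\partial_tf$ is non-negative and concentrated on $\{t\le{\rm cut}(v)\}$, where $r(\gamma^v_t)=t$. So $\nu$ is a non-negative measure, and
\begin{equation}\label{eq:nu}
\nu(\{t_0<r<t_1\})\le C\sinh^{n-1}(t_1)\big(\Theta(t_0)-\Theta(t_1)\big).
\end{equation}

Assume that $h(F)=n-1$, and fix $L>1$ and $\eps\in(0,\frac12)$. There are arbitrarily large $R$ with
\[
\Theta(R+L)>(1-\eps)\Theta(R-L),
\]
since otherwise $\Theta$ would decay exponentially and $h(F)<n-1$. For such $R$ let $E:=\{R<r<R+1\}$. Then $\mu(E)\ge C^{-1}\sinh^{n-1}(R)\,\Theta(R+L)>0$, and \eqref{eq:nu} gives
\[
\nu(\{|r-R|<L\})\le C(L)\,\eps\,\mu(E).
\]
Let $D(y)$ be the open ball of radius $L-1$ about $y$ for the distance $\max\{\sfd(x,y),\sfd(y,x)\}$. For $y\in E$ it lies in $\{|r-R|<L\}$, and its $\mu$-measure is bounded uniformly in $y\in\tilde M$. By Fubini's theorem,
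\[
\int_E\nu(D(y))\,\dd\mu(y)\le C'(L)\,\eps\,\mu(E).
\]
Since $L$ and $\eps$ are arbitrary, we find points $y_j$ with $r(y_j)\to\infty$ such that the $\nu$-measure of the ball of radius $j$ about $y_j$ tends to $0$.

Choose $\alpha_j\in\Gamma$ with $\alpha_j^{-1}y_j$ in a fixed compact set. The functions $r\circ\alpha_j-r(y_j)$ are $1$-Lipschitz and, on each compact set, eventually uniformly semiconcave. A subsequence converges locally uniformly to a locally semiconcave function $u$. By \eqref{eq:stab} it satisfies $F^*(\dd u)=1$ a.e.\ and $\Lap u=n-1$. By Lemma \ref{le:reg}, $u$ is smooth.

\medskip
\noindent{\bf Step 2: the flow of such a solution.}
Let $\mathcal B$ be the set of smooth functions on $\tilde M$ with $F^*(\dd u)=1$ and $\Lap u=n-1$. Let $\Lambda$ be the union of the projections to the unit tangent bundle $SM$ of the graphs of $\nabla u$, $u\in\mathcal B$. It is non-empty and invariant under the geodesic flow $\phi_t$. It is also closed: $\mathcal B$ is $\Gamma$-invariant and uniformly semiconcave, so by \eqref{eq:stab} and Lemma \ref{le:reg} it is compact modulo constants, with convergence of the gradients. Lemma \ref{le:cone} with $s=\exp$ gives $R_v=-\Id$ on $v^\perp$ for every $v\in\Lambda$.

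Identify $T_vSM$ with the initial data $(I(0),I'(0))$ of the Jacobi fields $I$ along $\gamma^v$ with $I'(0)\perp v$. We give $SM$ the Sasaki metric $|I(0)|_{g_v}^2+|I'(0)|_{g_v}^2$. For $v\in\Lambda$, normal Jacobi fields solve $I''=I$.

Let $v=\nabla u(x)$ with $u\in\mathcal B$, let $\Fl_t$ be the flow of $\nabla u$, and let $w\perp v$. By Lemma \ref{le:cone}, $I(t):=\dd\Fl_t(w)$ is a normal Jacobi field of length $e^t|w|$ for all $t\in\R$. Hence $I'(0)=w$. The tangent space at $v$ to the graph of $\nabla u$ is therefore spanned by $(v,0)$ and the vectors $(w,w)$, $w\perp v$. Its orthogonal complement is
\[
E^s_v:=\{(w,-w):w\perp v\},\qquad\text{and}\qquad|\dd\phi_1(\xi)|=e^{-1}|\xi|\quad\forall\xi\in E^s_v.
\]

\medskip
\noindent{\bf Step 3: conclusion.}
Let $\Delta$ be the Sasaki distance from $\Lambda$. Given $v'\in SM\setminus\Lambda$, let $v\in\Lambda$ be a nearest point, and let $\xi$ be the initial velocity of a minimizing Sasaki geodesic from $v$ to $v'$, with $|\xi|=\Delta(v')$. The set $\Lambda$ contains the projection of a graph through $v$, so $\xi$ is orthogonal to it, that is, $\xi\in E^s_v$. As $\phi_1(v)\in\Lambda$ and $\phi_1$ is smooth on the compact manifold $SM$,
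\[
\Delta(\phi_1(v'))\le e^{-1}|\xi|+C|\xi|^2\le\tfrac12\Delta(v')
\]
whenever $\Delta(v')$ is small. Thus for all small $\delta$, the map $\phi_1$ sends $\{\Delta\le\delta\}$ into $\{\Delta\le\delta/2\}$. Since it preserves the Liouville volume, the open set $\{\delta/2<\Delta<\delta\}$ has measure zero, and so is empty. As $SM$ is connected, this forces $\Lambda=SM$.

The flag curvature is therefore identically $-1$, and $F$ is Riemannian by Akbar-Zadeh's theorem.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AZ} H. Akbar-Zadeh, \emph{Sur les espaces de Finsler \`a courbures sectionnelles constantes}, Acad. Roy. Belg. Bull. Cl. Sci. 74 (1988).
\bibitem{AGH} L. Andersson, G. Galloway, R. Howard, \emph{A strong maximum principle for weak solutions of quasi-linear elliptic equations with applications to Lorentzian and Riemannian geometry}, Comm. Pure Appl. Math. 51 (1998).
\bibitem{BCS} D. Bao, S.-S. Chern, Z. Shen, \emph{An introduction to Riemann--Finsler geometry}, Springer, 2000.
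\bibitem{CS} P. Cannarsa, C. Sinestrari, \emph{Semiconcave functions, Hamilton--Jacobi equations, and optimal control}, Birkh\"auser, 2004.
\bibitem{CG1} J. Cheeger, D. Gromoll, \emph{The splitting theorem for manifolds of nonnegative Ricci curvature}, J. Differential Geom. 6 (1971).
\bibitem{CG2} J. Cheeger, D. Gromoll, \emph{On the structure of complete manifolds of nonnegative curvature}, Ann. of Math. 96 (1972).
\bibitem{Cheng} S.-Y. Cheng, \emph{Eigenvalue comparison theorems and its geometric applications}, Math. Z. 143 (1975).
\bibitem{Connell} C. Connell, X. Dai, J. N\'u\~nez-Zimbr\'on, R. Perales, P. Su\'arez-Serrato, G. Wei, \emph{Maximal volume entropy rigidity for ${\sf RCD}^*(-(N-1),N)$ spaces}, J. Lond. Math. Soc. 104 (2021).
\bibitem{CR} P. Conner, F. Raymond, \emph{Injective operations of the toral groups}, Topology 10 (1971).
\bibitem{DPG} G. De Philippis, N. Gigli, \emph{From volume cone to metric cone in the nonsmooth setting}, Geom. Funct. Anal. 26 (2016).
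\bibitem{Gigli} N. Gigli, \emph{The splitting theorem in non-smooth context}, arXiv:1302.5555.
\bibitem{GT} D. Gilbarg, N. Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.
\bibitem{Gromov} M. Gromov, \emph{Groups of polynomial growth and expanding maps}, Publ. Math. IH\'ES 53 (1981).
\bibitem{KY} C.-W. Kim, J.-W. Yim, \emph{Finsler manifolds with positive constant flag curvature}, Geom. Dedicata 98 (2003).
\bibitem{LW} F. Ledrappier, X. Wang, \emph{An integral formula for the volume entropy with applications to rigidity}, J. Differential Geom. 85 (2010).
\bibitem{Liu} G. Liu, \emph{A short proof to the rigidity of volume entropy}, Math. Res. Lett. 18 (2011).
\bibitem{LMO} Y. Lu, E. Minguzzi, S. Ohta, \emph{Comparison theorems on weighted Finsler manifolds and spacetimes with $\epsilon$-range}, Anal. Geom. Metr. Spaces 10 (2022).
\bibitem{Mather} J. Mather, \emph{Action minimizing invariant measures for positive definite Lagrangian systems}, Math. Z. 207 (1991).
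\bibitem{Milnor} J. Milnor, \emph{A note on curvature and fundamental group}, J. Differential Geom. 2 (1968).
\bibitem{OhtaSusp} S. Ohta, \emph{Products, cones, and suspensions of spaces with the measure contraction property}, J. Lond. Math. Soc. 76 (2007).
\bibitem{OhtaInt} S. Ohta, \emph{Finsler interpolation inequalities}, Calc. Var. Partial Differential Equations 36 (2009).
\bibitem{OhtaS} S. Ohta, \emph{Vanishing $S$-curvature of Randers spaces}, Differential Geom. Appl. 29 (2011).
\bibitem{OhtaSpl} S. Ohta, \emph{Splitting theorems for Finsler manifolds of nonnegative Ricci curvature}, J. Reine Angew. Math. 700 (2015).
\bibitem{ShenVol} Z. Shen, \emph{Volume comparison and its applications in Riemann--Finsler geometry}, Adv. Math. 128 (1997).
\bibitem{Shen} Z. Shen, \emph{Lectures on Finsler geometry}, World Scientific, 2001.
\bibitem{Carnot} \emph{Sub-Finsler Carnot groups do not satisfy the curvature-dimension condition}, preprint, arXiv:2612.07494 (2026).
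\bibitem{WW} G. Wei, W. Wylie, \emph{Comparison geometry for the Bakry--Emery Ricci tensor}, J. Differential Geom. 83 (2009).
\bibitem{Welsh} D. J. Welsh, \emph{Manifolds that admit parallel vector fields}, Illinois J. Math. 30 (1986).
\end{thebibliography}

\end{document}
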